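# Degenerations of convex projective structures in higher dimensions: real trees and vanishing entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the dynamics of any finite family of interval exchanges occurs at infinity of the space of convex projective structures on a closed hyperbolic $n$-manifold, for every $n\ge3$. The manifold may be chosen among the finite covers of any closed arithmetic manifold of simplest type. The limit is a non-Archimedean Hilbert geometry whose metric space is a real tree, and the fundamental group induces the given exchanges on a segment of this tree. In particular, non-simplicial degenerations exist in all dimensions. We also construct degenerations with positive systole in dimensions $5$, $6$ and $7$. The first gives a closed hyperbolic $5$-manifold on which the Hilbert entropy is arbitrarily small, which answers a question of Crampon in that dimension.

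## 1. Introduction

A convex projective structure on a closed $n$-manifold $M$ identifies $M$ with the quotient of a properly convex open set $\Omega\subset\mathbb P(\mathbb R^{n+1})$ by $\Gamma=\pi_1(M)$. We write $\mathfrak P(M)$ for the space of marked structures. Its ideal points were interpreted by Alessandrini [Al] as actions on buildings. For hyperbolic $\Gamma$, Flamm and Parreau [FP] interpreted them as actions, without global fixed point, on the metric space $X_\Omega$ of a Hilbert geometry over a non-Archimedean ordered field.

These results leave open which actions occur. For surfaces, Thurston's measured laminations already give a large supply. In higher dimensions the standard source of degenerations is bending along totally geodesic hypersurfaces that are disjoint [JM] or orthogonal [Bo]. Bending along a geodesic lamination gives nothing more, since for $n\geq3$ all leaves of a codimension-one geodesic lamination of a closed hyperbolic manifold are closed [Ze]. One might therefore expect the degenerations of a fixed manifold to be simplicial, with finitely many combinatorial types. The purpose of this article is to show that both expectations fail in every dimension, and to give new examples at the opposite extreme, where the systole tends to infinity.

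### 1.1. Degenerations to real trees

An *interval exchange* cuts $[0,1]$ into finitely many intervals and permutes them by translations. For a holonomy $\rho$, the *Hilbert length* $\ell_\rho(\gamma)$ is the logarithm of the ratio between the largest and smallest moduli of the eigenvalues of $\rho(\gamma)$.

**Theorem A.** *Let $M_0$ be a closed arithmetic hyperbolic manifold of simplest type and of dimension $n\ge3$. Let $\psi_1,\dots,\psi_r$ be interval exchanges. There are a finite cover $M$ of $M_0$, a minimal isometric action of $\Gamma=\pi_1(M)$ on a real tree $\mathcal T$, and a path $(\rho_\lambda)_{\lambda\ge0}$ in the component of $\mathfrak P(M)$ containing the hyperbolic structure, with the following properties.*

1. *For all $\gamma\in\Gamma$, the ratio $\ell_{\rho_\lambda}(\gamma)/\lambda$ tends to the translation length of $\gamma$ in $\mathcal T$ as $\lambda\to\infty$.*
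2. *For every sequence $\lambda_k\to\infty$ and non-principal ultrafilter $\omega$, the ultralimit of the $\rho_{\lambda_k}$ preserves an open properly convex set $\Omega$ over the Robinson field $\mathbb R_\omega$, such that $X_\Omega$ is equivariantly isometric to $\mathcal T$.*
3. *There is a segment $I=[0,1]$ in $\mathcal T$ such that, for all but countably many $p\in I$, the set $\Gamma p\cap I$ is the orbit of $p$ under $\langle\psi_1,\dots,\psi_r\rangle$.*

*The cover $M$ depends on the permutations of the $\psi_i$, but not on the lengths of the intervals.*

A translation between subintervals of $[0,1]$ can be cut into pieces with disjoint domain and range, and each piece extends to an exchange of order two. Hence Theorem A realizes every finite system of orientation-preserving partial isometries. This includes the surface, axial and exotic types of Rips' classification [GLP].

**Corollary B.** *For every $n\ge3$ there is a closed hyperbolic $n$-manifold whose convex projective structures degenerate to non-simplicial real trees, and also to infinitely many simplicial trees, no two of which are equivariantly homeomorphic.*

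We know of no earlier degeneration of convex projective structures to a non-simplicial tree in dimension at least three.

The proof bends $M$ along a *branched* totally geodesic hypersurface. Infinitesimal bending of this kind was studied by Bart–Scannell [BS] and Monroe [Mo]. To integrate it, one must solve an equation in $\mathrm{GL}(2,\mathbb R)$ at each component of the branch locus, as in Kapovich's work on Gromov–Thurston manifolds [Ka]; see also [BV, MST].

There are two new steps. We solve these equations while the parameters tend to infinity at rates given by arbitrary weights on a train track (Lemma 3.1). We then compute the resulting Hilbert metrics up to a bounded error (Proposition 4.6).

### 1.2. Degenerations with positive systole

The *systole* of a structure is the least displacement of a point of $\Omega$ by a non-trivial element of $\Gamma$. Its *entropy* is the exponential growth rate of an orbit for the Hilbert metric. Crampon [Cr] proved that hyperbolic structures maximize the entropy among strictly convex ones, and asked whether it has a positive lower bound.

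Nie [Ni] gave a negative answer in dimensions $2$, $3$ and $4$; see also [ABC]. Along his families the systole tends to infinity. They are built from compact hyperbolic Coxeter simplices, which do not exist in higher dimensions. Call $\Omega$ *indecomposable* if its cone is not a direct sum of two cones.

**Theorem C.** *For $n\in\{5,6,7\}$ there are a closed $n$-manifold $M$ and convex projective structures $\Omega_t/\Gamma$ on $M$, with $\Omega_t$ indecomposable, such that for some $c>0$ and all large $t$*
$$\operatorname{systole}\ \ge\ c\log t,\qquad \operatorname{entropy}\ \le\ \frac1{c\log t}.$$
*For $n=5$, the manifold $M$ is hyperbolic and the domains $\Omega_t$ are strictly convex.*

The reflection groups used here are known. They are the prisms of Kaplinskaja [Kp] and Benoist [Be2], whose deformations are studied in [CLM]. Our contribution is a general entropy estimate (Proposition 5.1) and the choice of a path to which it applies. We do not settle Crampon's question for strictly convex manifolds of dimension at least six.

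### 1.3. Structure of the paper

Section 2 collects the results we quote. Section 3 constructs the manifolds and structures of Theorem A. Section 4 identifies their limits and proves Theorem A and Corollary B. Section 5 proves Theorem C and is independent of Sections 3 and 4.

## 2. Preliminaries

### 2.1. Cones and Hilbert metrics

Let $C$ be an open convex cone containing no line. Each $x\in C$ defines a norm
$$\|\xi\|_x=\inf\{a>0: ax\pm\xi\in C\},$$
with closed unit ball $K_x\ni x$. The Hilbert metric, normalized as in [FP], is
$$d([x],[y])=\log\|x\|_y+\log\|y\|_x .$$
It is additive along projective segments. For every linear form $\phi$ positive on $C$,
$$\|\xi\|_x\le\|y\|_x\,\|\xi\|_y,\qquad |\phi(\xi)|\le\|\xi\|_x\,\phi(x). \tag{2.1}$$

### 2.2. Ultralimits

Fix $\lambda_k\to\infty$ and a non-principal ultrafilter $\omega$. The Robinson field $\mathbb R_\omega$ is the ultralimit of $(\mathbb R,|\cdot|^{1/\lambda_k})$. An open properly convex set $\Omega$ over $\mathbb R_\omega$ carries a Hilbert pseudo-distance, defined by absolute values of cross-ratios. The quotient metric space is $X_\Omega$.

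We use [FP, Theorem A] in the following form. Suppose that real convex domains $\Omega_k$ contain a fixed neighbourhood of a point $o$ and lie in a fixed properly convex set. Let $\Omega_\omega$ be the interior of their ultralimit. Then $X_{\Omega_\omega}$ is canonically isometric to the ultralimit of $(\Omega_k,d/\lambda_k,o)$. The isometry is equivariant for representations preserving $\Omega_k$ whose matrices have norm $e^{O(\lambda_k)}$.

### 2.3. Convexity and separability

We need three further results.

* **Koszul's criterion** [Ko]. If a closed affine manifold carries a smooth closed $1$-form $\alpha$ with $\nabla\alpha$ positive definite, then its developing map is a diffeomorphism onto an open convex set containing no line.
* **The Tietze–Nakajima theorem.** A connected, relatively closed, locally convex subset of an open convex set is convex.
* **Separability** [BHW]. Convex cocompact subgroups of a cocompact arithmetic lattice of simplest type are separable. By [Sc], a compact subset of the cover defined by a separable subgroup embeds in an intermediate finite cover.

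## 3. Bending along branched hypersurfaces

We use the hyperboloid $\mathbb H^n\subset\mathbb R^{n,1}$. For a unit spacelike vector $\nu$ and $s>0$, put
$$B_\nu(s)=\mathrm{Id}+(s-1)\langle\cdot,\nu\rangle\nu .$$

### 3.1. The closing lemma

In the Euclidean plane, let $B(\theta,s)$ be the map that fixes the line of angle $\theta$ and multiplies its normal by $s$. Fix angles $0<\varphi_1<\varphi_2<\varphi_3=\pi/2<\varphi_4<\pi$, and set
$$\Phi(\mathbf t)=B(\varphi_1,t_1)B(\varphi_2,t_2)B(\varphi_3,t_3)B(\varphi_4,t_4).$$

**Lemma 3.1 (Closing lemma).** *For every $k$ there is $\delta>0$ with the following property. Let $E$ and $E'$ each be a product of at most $k$ matrices $B(\theta,s)$ with $|\theta|<\delta$ and $s\ge1$. Assume $\det E=\det E'=S$.*

1. *The singular values of $E$ are within a factor $2$ of $1$ and $S$.*
2. *There are $\mathbf t,\mathbf t'\in[1/3,3]^4$, depending continuously on $(E,E')$, such that*
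$$E\,\Phi(\mathbf t)\,E'^{-1}\,\Phi(\mathbf t')=\mathrm{Id}.$$
*If $E=E'=\mathrm{Id}$, then $\mathbf t=(1,1,2,1)$ and $\mathbf t'=(1,1,\frac12,1)$.*

*Proof.* Put $D_b=\operatorname{diag}(b,1)=\Phi(1,1,b,1)$. Let $\Pi_i$ be the orthogonal projection onto the normal of the direction $\varphi_i$. At $(1,1,b,1)$, the image of $d\Phi$ is spanned by
$$\Pi_1D_b,\quad \Pi_2D_b,\quad \Pi_3D_b,\quad D_b\Pi_4 .$$
The matrices $\Pi_1,\Pi_2,\Pi_3$ form a basis of the symmetric matrices, and $D_b\Pi_4D_b^{-1}$ is not symmetric when $b\neq1$. So $\Phi$ is a local diffeomorphism there for $b=2$ and for $b=\frac12$.

The matrix $E/S$ is a continuous function of the angles and of the numbers $1/s\in[0,1]$. It equals $\operatorname{diag}(1/S,1)$ when all angles vanish. Hence, as $\delta\to0$, uniformly in the parameters $s$,
$$x=E_{12}/E_{22}\to0,\qquad y=E_{21}/E_{22}\to0,\qquad p=S/E_{22}\to1 .$$
Let $U(x)$ and $L(y)$ be the upper and lower unipotent matrices with off-diagonal entries $x$ and $y$. Then
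$$E=U(x)\operatorname{diag}(p,S/p)L(y),$$
which proves (1). Decompose $E'$ in the same way. For small $\delta$, the local inverses of $\Phi$ solve
$$\Phi(\mathbf t)=L(-y)D_2L(y'),\qquad \Phi(\mathbf t')=\big(U(x)\operatorname{diag}(2p/p',\,p'/p)\,U(-x')\big)^{-1},$$
because the right sides are close to $D_2$ and $D_{1/2}$. Multiplying out proves (2). ∎

### 3.2. The weighted diagram

Write $M_0=\Gamma_0\backslash\mathbb H^n$, and assume after passing to a cover that $M_0$ is oriented. Subspaces defined over the field of definition of $\Gamma_0$ are called *rational*. Rational totally geodesic subspaces have cocompact stabilizers.

Fix a rational $\widetilde N\subset\mathbb H^n$ of codimension two. The group $A<\Gamma_0$ fixing the plane $\widetilde N^\perp$ pointwise has finite index in the stabilizer of $\widetilde N$, so $N=A\backslash\widetilde N$ is closed.

We may assume that each $\psi_i$ exchanges $k$ intervals, and sends the $j$-th to position $\sigma_i(j)$. Rational directions are dense in $\widetilde N^\perp$. Choose an angular coordinate in which $\pi/2$ is a rational direction. Choose the $\varphi_i$ to be rational directions, take $\delta$ from Lemma 3.1, and choose rational directions $-\delta<\theta_1<\dots<\theta_k<\delta$. We also require $\delta$ to be smaller than $\varphi_1$, $\pi/2-\varphi_1$, $\varphi_4-\pi/2$ and $\pi-\varphi_4$.

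We define a diagram of *switches* and *branches*. Each branch has a direction, a weight, and equally many tails and heads, which are switches. Start with switches $a_i,b_i,c_{ij}$, for $i\le r$ and $j\le k$, and the following branches.

| Tails | Heads | Direction | Weight |
|---|---|---|---|
| $b_1,\dots,b_r$ | $a_1,\dots,a_r$ | $\theta_1$ | $1$ |
| $a_i$ | $c_{ij}$ | $\theta_j$ | length of the $j$-th interval of $\psi_i$ |
| $c_{ij}$ | $b_i$ | $\theta_{k+1-\sigma_i(j)}$ | the same length |

The first branch is the *trunk*. Add a second copy of this diagram with heads and tails interchanged, and write $v^*$ for the copy of a switch $v$. Finally, for every original switch $v$ and every $i\le4$, add two *auxiliary* branches $v\to v^*$ and $v^*\to v$, of direction $\varphi_i$ and weight $0$.

A branch of direction $\theta$ occupies the ray $\theta$ at each tail and the ray $\theta+\pi$ at each head. Going counterclockwise around a switch, one meets the outgoing weighted branches, four auxiliary branches, the incoming weighted branches, and four more auxiliary branches. Consecutive rays make acute angles. The incoming and outgoing weights have the same sum $w_v>0$.

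### 3.3. Realization in a finite cover

For a rational direction $\theta$, let $\mathbb H_\theta\supset\widetilde N$ be the corresponding hyperplane. Let $\Gamma_\theta<\Gamma_0$ be the subgroup fixing its normal vector.

**Lemma 3.2.** *For all $m\geq1$ and $R>0$, some finite cover of $\Gamma_\theta\backslash\mathbb H_\theta$ contains $m$ degree-one lifts of $N$, with disjoint embedded $R$-collars and connected complement.*

*Proof.* The group $A$ acts freely and properly on the two components $D^\pm$ of $\partial\mathbb H_\theta\setminus\partial\widetilde N$. Pairs of fixed points of elements of $\Gamma_\theta$ are dense. Choose $g_1,g_2\in\Gamma_\theta$ whose four fixed points lie in distinct $A$-orbits, with one fixed point of $g_1$ in $D^-$ and the other three in $D^+$.

Take small half-spaces about these four points, whose $A$-translates are pairwise disjoint and avoid the $R$-neighbourhood of $\widetilde N$. Replace the $g_i$ by high powers. By Klein's combination theorem, $\langle A,g_1,g_2\rangle$ is a convex cocompact free product. Its quotient is $A\backslash\mathbb H_\theta$ with two handles attached outside the collar of $N$.

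The first handle makes the complement of $N$ connected. The $m$-fold cyclic cover dual to the second handle therefore contains $m$ copies of $N$ with connected complement. Apply separability to a compact set containing their collars and arcs in the complement that join all their sides. ∎

For a branch of direction $\theta$ with $m$ tails, cut this cover along the $m$ copies of $N$. The result is a connected *sheet*. It leaves $m$ of its boundary components in direction $\theta$ and the other $m$ in direction $\theta+\pi$. Take one copy of $N$ for each switch and attach the sheets as the diagram prescribes. We obtain a compact connected complex $\Sigma$ immersed in $M_0$.

**Proposition 3.3.** *If $R$ is large, then $\Sigma$ is $\pi_1$-injective and lifts to an embedding in a finite cover $M$ of $M_0$.*

*Proof.* The universal cover $\widetilde\Sigma$ is a tree of convex pieces. A shortest path in it maps to a broken geodesic in $\mathbb H^n$ whose inner segments have length at least $2R$.

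Let $\theta_0\in(0,\pi/2)$ bound from below the angles between rays at switches. At a break, the two directions have opposite components along the branch locus, and their normal components make an angle of at least $\theta_0$. So the angle at the break is at least $\theta_0$.

For large $R$, such broken geodesics are uniform quasi-geodesics with distinct endpoints. Thus $\widetilde\Sigma$ embeds in $\mathbb H^n$, and $\pi_1(\Sigma)$ embeds as a convex cocompact subgroup of $\Gamma_0$. Separability finishes the proof. ∎

The manifold $M=\Gamma\backslash\mathbb H^n$ does not depend on the weights. In $\mathbb H^n$, we call the lifts of sheets *walls* and the lifts of the copies of $N$ *bindings*. The closures of the complementary components are *tiles*. A wall $H$ of direction $\theta$ has a weight $w_H$ and a unit normal $\nu_H$ of direction $\theta+\pi/2$. We say that $\nu_H$ points to the *left* of $H$.

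Let $Z$ be a component of the preimage of $\Sigma$. The incidence graph of its walls and bindings is a tree. The closures of the components of $\mathbb H^n\setminus Z$ are the *regions* of $Z$.

**Lemma 3.4.** *Regions and tiles are convex, and occupy at most one wedge at each binding. The boundary of a region is connected. The incidence graph of tiles and components $Z$ is a tree.*

*Proof.* All wedges are acute. The metric completion of a complementary component is therefore a complete hyperbolic manifold with convex boundary, and it embeds as a convex set.

A region and the closure of its complement are closed connected sets covering $\mathbb H^n$. Their intersection is connected, because $\mathbb H^n$ is simply connected. Consequently each region of $Z$ contains exactly one tile adjacent to $Z$. So $Z$ separates any two tiles adjacent to it, which proves the last assertion. ∎

### 3.4. The projective structures

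Fix $\lambda\ge0$. Give each branch of weight $w>0$ the parameter $s=e^{\lambda w}$. At an original switch $v$, let $E$ be the counterclockwise product of the matrices $B(\theta,s)$ of the outgoing weighted branches. Let $E'$ be the clockwise product for the incoming ones. Both have determinant $e^{\lambda w_v}$.

Lemma 3.1 provides $\mathbf t$ and $\mathbf t'$. Give the auxiliary branches $v\to v^*$ the parameters $t_i$, and the branches $v^*\to v$ the parameters $1/t_i'$. Every wall $H$ now has a parameter $s_H$.

Fix a tile $P_0$ and set $G_{P_0}=\mathrm{Id}$. For tiles $P$ and $P'$ on the right and left of a wall $H$, require
$$G_{P'}=G_P\,B_{\nu_H}(s_H).$$
Around a binding over $v$, the product of the factors is trivial by Lemma 3.1. Over $v^*$, the rays are rotated by $\pi$ and each factor is replaced by its inverse. The factors are symmetric, so this product is the inverse transpose of the previous one and is also trivial. Thus the matrices $G_P$ are well defined.

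On the future cone of $\mathbb R^{n,1}$, define $F=G_P$ over each tile $P$. This map is continuous, and it is equivariant for the representation $\rho_\lambda(\gamma)=G_{\gamma P_0}\gamma$.

**Proposition 3.5.** *The map $F$ is a homeomorphism onto an open convex cone $C_\lambda$ containing no line. The resulting structures form a path in the component of the hyperbolic structure. For $z\in P$, the linear form $\phi_z=-\langle z,G_P^{-1}\cdot\rangle$ is positive on $C_\lambda$.*

*Proof.* The solution at $\lambda=0$ is joined to the trivial solution by $\mathbf t=(1,1,b,1)$ and $\mathbf t'=(1,1,1/b,1)$, for $1\le b\le2$. In the normal plane to a binding, $F$ induces a covering of the circle of directions. By continuity its degree is one. So $F$ is a local homeomorphism for all these parameters.

It defines an affine structure on the closed manifold obtained by dividing the future cone by $\Gamma$ and by the homothety of ratio $2$. In its charts, consider $u(\xi)=\sqrt{-\langle G_P^{-1}\xi,G_P^{-1}\xi\rangle}$. The differential of $u$ at $F(z)$ is $\phi_z$. This is continuous across a wall $H$, because $\langle z,\nu_H\rangle=0$ on $H$. Hence $u$ is $C^{1,1}$ and locally concave.

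The closed form $\alpha=-d\log u$ descends to the quotient, and $\nabla\alpha$ is uniformly positive definite on the pieces. Write $\alpha=\alpha_0+dh$ with $\alpha_0$ smooth and closed. Mollify $h$ in affine charts and patch with a partition of unity. The mollifications converge in $C^1$, so the error terms from the partition tend to zero and positivity is retained. Koszul's criterion now applies.

Finally, $u$ is positive, concave and homogeneous on $C_\lambda$. Therefore $\phi_z\ge u>0$ there. ∎

From now on $d_\lambda$ denotes the Hilbert metric pulled back to $\mathbb H^n$. We abbreviate $\|\cdot\|_{F(z)}$ and $K_{F(z)}$ to $\|\cdot\|_z$ and $K_z$.

**Lemma 3.6.** *Every compact subset of $\mathbb H^n$ lies in a finite union $U$ of tiles whose image in $\mathbb P(C_\lambda)$ is convex for all $\lambda$.*

*Proof.* We may assume that the compact set is a ball $Q$. If a component $Z$ misses $Q$, let $U_Z$ be its region containing $Q$. Otherwise, choose a finite subtree of the incidence tree of $Z$ containing all walls and bindings that meet $Q$. Let $U_Z$ be the union of the regions containing a member of this subtree.

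At a binding in the subtree, $U_Z$ contains every wedge. Consider any other binding $v$. Since regions have connected boundary, a region of $U_Z$ containing $v$ contains the wall leading from $v$ towards the subtree. So $U_Z$ occupies at most the two wedges adjacent to that wall. These are acute, and their union remains convex after any bending along the wall. By the Tietze–Nakajima theorem, the image of $U_Z$ is convex.

The set $U=\bigcap_Z U_Z$ is a union of tiles. A tile is determined by the regions containing it, and only finitely many $Z$ meet $Q$. So the union is finite. ∎

## 4. The limiting Hilbert geometry

### 4.1. The dual tree

We adapt the construction of a tree from a system of isometries [GL]. To each wall or binding $X$ associate an interval $I_X=[0,w_X]$.

At a binding $v$, let $P_v$ be the tile just before the outgoing weighted walls. Give its wedge height $0$, and let the height increase by $w_H$ on crossing $H$ from right to left. For $H\supset v$, identify $I_H$ by a translation with the subinterval of $I_v$ between the heights of its two wedges.

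For one component $Z$, these identifications glue intervals along closed subintervals in the pattern of a tree. The result is a real tree in which every $I_X$ embeds. By Lemma 3.4, a tile $P$ adjacent to $Z$ determines a single point $p_P$ of this real tree. Glue the trees of the different components at the points $p_P$. By Lemma 3.4 again, we obtain a real tree $\mathcal T$. The group $\Gamma$ acts on it, preserving the coordinates on the intervals.

**Proposition 4.1.** *The action on $\mathcal T$ is minimal and satisfies Theorem A(3).*

*Proof.* Auxiliary walls glue the top of each $I_v$ to the bottom of another such interval, and its bottom to the top of another. So $\mathcal T$ is a union of lines. It is also a union of finitely many orbits of segments, so it lies at bounded distance from any invariant subtree. Such a subtree contains every line. This proves minimality.

Let $I=I_H$ for a wall $H$ over the trunk. Passing through the switches $a_i,c_{ij},b_i$ identifies the $j$-th interval of $\psi_i$ in one trunk wall with its $\psi_i$-image in another. So each $\psi_i$ is induced piecewise by elements of $\Gamma$.

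Conversely, suppose that $p$ and $\gamma p$ lie in $I$ and that $p$ is not one of the countably many points $p_P$. Then $H$ and $\gamma H$ lie in the same component $Z$. The point $\gamma p$ is interior to every interval along the path joining them in the incidence tree, so this path uses no auxiliary wall. Between consecutive trunk walls, the coordinate is unchanged or is changed by some $\psi_i^{\pm1}$. ∎

### 4.2. The unit balls

Assume $\lambda\ge1$. For symmetric convex bodies, $K\lesssim K'$ means $K\subset cK'$ for some constant $c$. The notation $K\asymp K'$ means that this holds in both directions. Unless stated otherwise, constants are independent of $\lambda$ and of the points, walls and bindings involved.

Let $O_z$ be the unit ball of the Euclidean product $\langle a,b\rangle+2\langle a,z\rangle\langle b,z\rangle$. We have $O_z\asymp O_{z'}$ when $z$ and $z'$ are at bounded hyperbolic distance. If $\nu\perp z$ and $s\geq1$, then
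$$O_z\lesssim K\lesssim B_\nu(s)O_z\quad\Longrightarrow\quad K\asymp B_\nu(1/\|\nu\|_K)\,O_z . \tag{4.1}$$
Indeed, the component in $\nu^\perp$ of a point of $K$ lies in a bounded multiple of $K$, and hence so does its component along $\nu$.

For a wall $H$, let $P_H$ be the tile on its right. For a binding $v$, let $D$ be the unit disc of the normal plane and $E$ the product over the outgoing weighted walls. Let $\nu_v$ be a unit vector along the major axis of $ED$, chosen equivariantly. For a wall or binding $X$ and $p\in I_X$, put
$$K_X(p,z)=G_{P_X}\,B_{\nu_X}(e^{\lambda p})\,O_z .$$
For $z$ near $H$, both tiles $P$ adjacent to $H$ satisfy $K_H(p_P,z)\asymp G_PO_z$.

**Lemma 4.2.** *If $v\subset H$, $p\in I_H\subset I_v$, and $z$ is at bounded distance from $v$, then $K_H(p,z)\asymp K_v(p,z)$.*

*Proof.* We may take $z\in v$ and $G_{P_v}=\mathrm{Id}$. All matrices involved then fix the span of $v$, so we work in the normal plane.

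Going around $v$, the ellipses $G_PD$ increase from $D$ to $ED$ across the outgoing walls. They change by bounded factors across the auxiliary walls, and decrease across the incoming walls. Hence the ellipse $\mathcal E=G_{P_H}B_{\nu_H}(e^{\lambda p})D$ satisfies
$$D\lesssim\mathcal E\lesssim ED\asymp B_{\nu_v}(e^{\lambda w_v})D,$$
where we used Lemma 3.1(1). By (4.1), $\mathcal E\asymp B_{\nu_v}(a)D$ for some $a$. Comparing areas gives $a\asymp e^{\lambda p'}$, where $p'$ is the coordinate of $p$ in $I_v$. ∎

Choose $\varepsilon$ small enough that the $3\varepsilon$-neighbourhoods of the bindings are disjoint and meet only the incident walls. Let $N_v$ be the closed $\varepsilon$-neighbourhood of $v$. Then choose $\varepsilon'\ll\varepsilon$. Let $N_H$ be the set of points within $\varepsilon'$ of $H$ and at distance at least $\varepsilon$ from all bindings. The sets $N_H$ are pairwise disjoint.

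For a wall or binding $X$, define
$$\pi_X(z)=\text{the point of }I_X\text{ nearest to }-\lambda^{-1}\log\|G_{P_X}\nu_X\|_z .$$

**Lemma 4.3.**

1. *If $z\in P$ is at distance at least $\varepsilon'$ from all walls, then $K_z\asymp G_PO_z$.*
2. *If $z\in N_X$, then $K_z\asymp K_X(\pi_X(z),z)$.*
3. *If $z\in N_H$ is at signed distance $\tau$ from $H$, positive on the left, then $\lambda\pi_H(z)=\log(1+s_H\tau_+)+O(1)$, where $\tau_+=\max(\tau,0)$.*

*Proof.* In case (1), $G_P^{-1}C_\lambda$ contains the cone over the $\varepsilon'$-ball about $z$. By Proposition 3.5, it lies in the dual of that cone. This proves (1).

Let $z\in N_H$ have nearest point $z_0\in H$, and normalize $G_{P_H}=\mathrm{Id}$. Write $s=s_H\ge1/3$. For some $c>0$ independent of $\varepsilon'$, the cone $C_\lambda$ contains
$$\{y+a\nu_H:\ y\in (z_0+cO_{z_0})\cap\nu_H^\perp,\ -c\le a\le cs\}.$$
The $\nu_H$-coordinate of $F(z)$ is $\sinh\tau$ if $\tau\le0$, and $s\sinh\tau$ otherwise. Since $\varepsilon'\ll c$, we get $K_z\gtrsim B_{\nu_H}(1+s\tau_+)O_z$.

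For the reverse inclusion, apply (2.1) to the forms $\phi_w$. Points $w\in H$ near $z_0$ give $\phi_w(F(z))=O(1)$, which bounds the $\nu_H^\perp$-components of vectors in $K_z$. A point $w$ at a fixed small distance to the right of $H$ gives $\phi_w(F(z))=O(1+s\tau_+)$, which bounds the last component. This proves (3), and (2) for walls.

Finally, let $z\in N_v$ and normalize $G_{P_v}=\mathrm{Id}$. Write $z=y+\eta$, with $y$ in the span of $v$ and $\eta$ normal to it. Near $v$ we have $F(y+\eta)=y+g(\eta)$, where $g$ is a positively homogeneous homeomorphism of the plane. By the proof of Lemma 4.2, $g(D)$ contains a fixed multiple of $D$ and lies in a fixed multiple of $ED$.

Thus $C_\lambda$ contains $y+2g(\eta)$ and a ball $y+cO_z$. Taking midpoints gives $K_z\gtrsim O_z$. Next, choose a point $z^+$ at bounded distance from $z$, as in (1), in a tile of height $w_v$ at $v$. Then $K_{z^+}\asymp K_v(w_v,z)$, so $\|F(z)\|_{z^+}=O(1)$. By (2.1), $K_z\lesssim K_v(w_v,z)$. Now (4.1) proves (2) for bindings. ∎

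### 4.3. The distance estimate

Define an equivariant map $\pi=\pi_\lambda:\mathbb H^n\to\mathcal T$ as follows. It equals $\pi_v$ on $N_v$, equals $\pi_H$ on the rest of $N_H$, and equals $p_P$ on the rest of a tile $P$. Write $p\approx q$ if $d_{\mathcal T}(p,q)=O(1/\lambda)$.

A *floor* of $P$ is a wall of positive weight that has $P$ on its left. The auxiliary walls separate the incoming from the outgoing weighted walls. Hence each binding lies on at most one floor of $P$.

**Lemma 4.4.** *We have $\pi\approx\pi_X$ on $N_X$. If $z\in P$ is at distance at least $\varepsilon$ from all bindings and at least $\varepsilon'$ from all floors of $P$, then $\pi(z)\approx p_P$.*

*Proof.* On $N_v\cap N_H$, Lemmas 4.2 and 4.3 give $K_v(\pi_v(z),z)\asymp K_v(\pi_H(z),z)$. So $\pi_v(z)\approx\pi_H(z)$.

For the second assertion, suppose first that $z\in N_H$. Then $w_H=0$, or $P$ is on the right of $H$, or $\tau=\varepsilon'$. In each case Lemma 4.3(3) applies. If $z$ lies in no $N_H$, then $K_z\asymp G_PO_z$. Either $\pi(z)=p_P$ by definition, or $z\in N_v$ and $K_v(\pi_v(z),z)\asymp K_v(p_P,z)$. ∎

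**Lemma 4.5.** *For $x$ and $y$ in the same tile,*
$$d_\lambda(x,y)\ \ge\ \lambda\,d_{\mathcal T}(\pi x,\pi y)+d_{\mathbb H}(x,y)-O(1).$$

*Proof.* By (2.1), both $\|F(x)\|_y$ and $\|F(y)\|_x$ are at least $\cosh d_{\mathbb H}(x,y)$. For every $X$, the larger of the two is at least $\exp(\lambda\,d_{\mathcal T}(\pi_Xx,\pi_Xy))$. This proves the inequality when $x$ and $y$ lie in one set $N_X$, and also when $\pi x\approx\pi y$.

Both $d_\lambda$ and $d_{\mathbb H}$ are additive along a segment in the tile $P$. It thus suffices to cut $[x,y]$ into boundedly many pieces of these two kinds.

Let $A_P$ be the set of points of $P$ at distance less than $\varepsilon$ from a binding or less than $\varepsilon'$ from a floor. Cut $[x,y]$ at its first and last points outside $A_P$, if there are any. At both points $\pi\approx p_P$. At most two pieces remain, and their interiors lie in $A_P$.

Each binding lies on at most one floor. So each remaining piece lies in a single $N_v$, or in $N_H\cup\bigcup_{v\subset H}N_v$ for a single floor $H$. In the second case, cut it at its first and last points in $N_H$. The middle part has both ends in $N_H$, and each outer part lies in one $N_v$. ∎

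**Proposition 4.6.** *For every compact $Q\subset\mathbb H^n$ there is a constant $c_Q$ such that, for all $x,y\in Q$ and $\lambda\ge1$,*
$$|d_\lambda(x,y)-\lambda\,d_{\mathcal T}(\pi x,\pi y)|\le c_Q .$$
*Moreover, the projective segment from $x$ to $y$ stays within hyperbolic distance $c_Q$ of $Q$.*

*Proof.* In this proof, constants may depend on $Q$. Take $U\supset Q$ from Lemma 3.6. A projective segment in $U$ meets each tile in an interval. Summing Lemma 4.5 over boundedly many tiles gives
$$d_\lambda(x,y)\ge\lambda\,d_{\mathcal T}(\pi x,\pi y)+d_{\mathbb H}(x,y)-O(1)\qquad(x,y\in U). \tag{4.2}$$

For the upper bound, fix $o\in\mathbb H^n$ and write $K_X(p)=K_X(p,o)$. All the sets $\pi_\lambda(Q)$ lie in one connected finite union of intervals $I_X$. If $p\in I_X\cap I_{X'}$, then $K_X(p)\asymp K_{X'}(p)$. This follows by applying Lemma 4.2 and the relation $K_H(p_P)\asymp G_PO_o$ along the finite chain of identifications between $X$ and $X'$. For $p\le q$ in one interval,
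$$K_X(p)\lesssim K_X(q)\lesssim e^{\lambda(q-p)}K_X(p).$$
Follow the geodesic from $\pi x$ to $\pi y$, and use Lemma 4.3 at its ends. We obtain $K_x\lesssim aK_y$ and $K_y\lesssim bK_x$ with $\log(ab)=\lambda\,d_{\mathcal T}(\pi x,\pi y)$. This is the upper bound.

If $z$ lies on the segment from $x$ to $y$, add (4.2) for the pairs $(x,z)$ and $(z,y)$. Comparison with the upper bound gives $d_{\mathbb H}(x,z)=O(1)$. ∎

### 4.4. Proof of Theorem A

Part (3) and minimality are Proposition 4.1.

**Lengths.** Fix $o$ in the interior of $P_0$. For $g=\rho_\lambda(\gamma)$, we have $d_\lambda(o,\gamma o)=\log(\|g\|\,\|g^{-1}\|)$ in the operator norm of $\|\cdot\|_o$. Let $\varrho$ be the spectral radius of $g$. For $m>n$, the Cayley–Hamilton theorem gives
$$\varrho^m\le\|g^m\|\le c_m\,\varrho^{m-n}\|g\|^n,$$
with $c_m$ depending only on $m$ and $n$. Applying this to $g$ and $g^{-1}$ gives
$$m\,\ell_{\rho_\lambda}(\gamma)\le d_\lambda(o,\gamma^mo)\le(m-n)\,\ell_{\rho_\lambda}(\gamma)+n\,d_\lambda(o,\gamma o)+2\log c_m .$$
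Divide by $\lambda$ and apply Proposition 4.6. Letting $\lambda\to\infty$ and then $m\to\infty$ proves (1).

**The embedding of the tree.** The cones $C_\lambda$ contain the cone over a fixed ball about $o$ and lie in its dual. The matrices $\rho_\lambda(\gamma)$ have norm $e^{O(\lambda)}$. Section 2.2 therefore applies and gives $\Omega_\omega$.

By Lemma 4.3(3), every $p\in\mathcal T$ is the limit of $\pi_{\lambda_k}(z_k)$ for some bounded sequence $z_k\in\mathbb H^n$. Conversely, for every bounded sequence, the points $\pi_{\lambda_k}(z_k)$ stay in a compact subtree and so have an $\omega$-limit. By Proposition 4.6, the classes of bounded sequences form an equivariant isometric copy of $\mathcal T$ in $X_{\Omega_\omega}$. Let $\Omega\subset\Omega_\omega$ be its preimage. It is invariant, and it is open because the fibres of $\Omega_\omega\to X_{\Omega_\omega}$ are open.

**Convexity.** Order vectors by the closed cone over $\Omega_\omega$. Let $x,y\in\Omega$, and choose $x',y'$ in the same fibres that are represented by bounded sequences. Choose lifts with $x'\le x\le cx'$ and $y'\le y\le cy'$, where $|c|=1$. Then, for $\alpha,\beta>0$, the points $\alpha x+\beta y$ and $\alpha x'+\beta y'$ lie in the same fibre. By the last assertion of Proposition 4.6, the second point is represented by a bounded sequence. So $\Omega$ is convex, and it is properly convex because it lies in $\Omega_\omega$.

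**The metric.** The inclusion gives $d_\Omega\ge d_{\Omega_\omega}$. Suppose $y\le ax$ and $x\le by$. Then $2ax-y$ and $2by-x$ lie in the fibres of $x$ and $y$, hence in $\Omega$. The cross-ratio of these four aligned points is $4ab$, and $|4|=1$. So $d_\Omega(x,y)\le\log|ab|$. It follows that $d_\Omega=d_{\Omega_\omega}$ on $\Omega$, and $X_\Omega=\mathcal T$. This proves (2). ∎

### 4.5. Proof of Corollary B

Take $r=1$ and let $\psi_1$ be the rotation by $\alpha\in(0,1)$. The manifold $M$ does not depend on $\alpha$.

If $\alpha$ is irrational, some orbit meets $I$ in an infinite set. This is impossible for a minimal simplicial action of a finitely generated group.

If $\alpha=j/m$ in lowest terms, subdivide all intervals into edges of length $1/m$. The tree is then simplicial with two orbits of edges, one for each copy of the diagram. It branches at the top of each $I_v$, where several auxiliary walls are attached. The stabilizer of a maximal unbranched arc acts on that arc through a group of order at most two. So such an arc has at most four edges.

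A loop in $\Sigma$ following auxiliary branches $a_1\to a_1^*\to a_1$ defines an element $\gamma$ of translation length $2$, for every $\alpha$. A period of $\gamma$ crosses at least $m/2$ maximal unbranched arcs. This number is invariant under equivariant homeomorphisms and is unbounded as $m\to\infty$. ∎

## 5. Reflection groups with small entropy

### 5.1. A criterion in terms of cyclic products

We recall Vinberg's theorem [Vi]. Let $\Delta=\{\alpha_i\ge0,\ i\in S\}$ be a projective polytope, and let $s_i=\mathrm{Id}-b_i\otimes\alpha_i$. Assume that the matrix $A_{ij}=\alpha_i(b_j)$ has diagonal entries $2$ and non-positive off-diagonal entries, with $A_{ij}=0$ exactly when $A_{ji}=0$. Assume also that each $A_{ij}A_{ji}$ equals $4\cos^2(\pi/m_{ij})$ for an integer $m_{ij}\geq 2$, or is at least $4$, in which case we put $m_{ij}=\infty$.

Then the $s_i$ generate the Coxeter group $W$ with labels $m_{ij}$, and the translates of $\Delta$ tile a convex set $\Omega$ with strict fundamental domain $\Delta$. The stabilizer of a point of $\Delta$ is generated by the reflections in the facets containing it. If all these stabilizers are finite, then $\Omega$ is open and the tiling is locally finite.

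A subset $J\subset S$ is *spherical* if it generates a finite group $W_J$. A *cyclic product* in $J$ is a number $A_{i_1i_2}A_{i_2i_3}\cdots A_{i_ki_1}$ with distinct indices in $J$.

**Proposition 5.1.** *Assume that $\Omega$ is open and properly convex. Suppose that every non-spherical subset of $S$ has a cyclic product of modulus at least $\Theta$, and that $R=|S|^{-1}\log\Theta-1$ is positive. Then every element of infinite order moves every point by more than $R$. The entropy is at most $(\log|\mathcal F|)/R$, where $\mathcal F$ is the union of the finite groups $W_J$.*

*Proof.* For $x\in\Delta$, let $J$ be the set of facets of $\Delta$ within distance $R$ of $x$. For $i\in J$ we have
$$2\log\|s_i\|=d(x,s_ix)\le2R$$
in the operator norm of $\|\cdot\|_x$. A cyclic product is the trace of a product of the rank-one operators $\mathrm{Id}-s_i$, so its modulus is at most the norm of that product. Every cyclic product in $J$ therefore has modulus at most $(1+e^R)^{|S|}<\Theta$. Hence $J$ is spherical.

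The folding map $\Omega\to\Delta$ is $1$-Lipschitz. So if $y=wy_0$ lies in the closed ball $B(x,R)$, with $y_0\in\Delta$, then every facet containing $y_0$ belongs to $J$. The coset $wW_J$ thus depends only on $y$, and it is locally constant. The ball is connected, so every chamber meeting it is $w\Delta$ with $w\in W_J$. This proves the first assertion.

If $d(x,wx)\le kR$, cut the segment from $x$ to $wx$ into $k$ equal parts. By the preceding paragraph, $w$ is a product of $k$ elements of $\mathcal F$. There are at most $|\mathcal F|^k$ such elements, which gives the entropy bound. ∎

### 5.2. Proof of Theorem C

**The group.** Let $n\in\{5,6,7\}$. The Coxeter diagram consists of a cycle with nodes $1,\dots,n$ and two further nodes $u,u'$. Both are joined to node $1$, and they are joined to each other with label $\infty$. All other edges have label $3$, except that the edge $\{3,4\}$ has label $4$ when $n=5$.

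Deleting one node of the cycle and one of $u,u'$ always leaves a spherical diagram:

| $n$ | Diagrams obtained |
|---|---|
| $5$ | $F_4\times A_1,\ B_5,\ D_5$ |
| $6$ | $A_5\times A_1,\ A_6,\ D_6,\ E_6$ |
| $7$ | $A_6\times A_1,\ A_7,\ D_7,\ E_7$ |

So every non-spherical subset contains the cycle or the pair $\{u,u'\}$.

**The Cartan matrix.** Let $t>1$. Take the symmetric Cartan matrix of the cycle, multiply its $(1,2)$ entry by $t$ and its $(2,1)$ entry by $t^{-1}$, and call the result $L$. Then
$$\det L=\begin{cases}-2-\sqrt2\,(t+t^{-1}),&n=5,\\ 2-t-t^{-1},&n=6,7.\end{cases}$$
All proper principal minors of $L$ are positive and independent of $t$. Each off-diagonal cofactor is a sum of two positive terms, one for each arc of the cycle between the two nodes. Hence all entries of $L^{-1}$ are negative. The number $\epsilon=-(L^{-1})_{11}$ is comparable to $1/t$ for large $t$.

Extend $L$ to a matrix $A$ by setting $A_{1u}=A_{u1}=A_{1u'}=A_{u'1}=-1$ and
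$$A_{uu'}=-\epsilon-(2+\epsilon)t^2,\qquad A_{u'u}=-\epsilon-(2+\epsilon)t^{-2}.$$
The new diagonal entries are $2$, and the other new entries are $0$. Then $A_{uu'}A_{u'u}\ge\max(4,2\epsilon t^2)$. The Schur complement of $L$ in $A$ is
$$(2+\epsilon)\begin{pmatrix}1&-t^2\\-t^{-2}&1\end{pmatrix}.$$
So $A$ has rank $n+1$, and its image is
$$V=\Big\{x:\ x_u+t^2x_{u'}=\sum_{i=1}^n\kappa_ix_i\Big\},\qquad \kappa_i=-(1+t^2)(L^{-1})_{1i}>0 .$$

**The domain.** Let the $\alpha_i$ be the coordinate functions on $V$, and let the $b_j$ be the columns of $A$. The polytope $\Delta$ is a prism over an $(n-1)$-simplex. Its vertex stabilizers are the finite groups in the table. By Vinberg's theorem, $W$ acts properly and cocompactly on an open convex set $\Omega_t$.

The diagram is connected, the $b_j$ span $V$, and the $\alpha_i$ span $V^*$. So the representation is irreducible. The largest subspace in the closed cone over $\Omega_t$ is invariant. It is not $V$, since $W$ is infinite. Hence $\Omega_t$ is properly convex.

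By irreducibility, $W$ permutes the indecomposable summands of the cone transitively. A reflection can move only a one-dimensional summand. If there were several summands, the cone would thus be simplicial and $W$ would be virtually abelian. This is impossible for an irreducible Coxeter group that is neither finite nor affine. So $\Omega_t$ is indecomposable.

**Conclusion.** The cycle has a cyclic product of modulus at least $t$. The pair $\{u,u'\}$ has one of modulus at least $2\epsilon t^2$, which is comparable to $t$. Proposition 5.1 therefore applies with $R$ comparable to $\log t$. It gives the stated bounds for $M=\Omega_t/\Gamma$, where $\Gamma<W$ is a fixed torsion-free subgroup of finite index.

For $n=5$ the construction extends to $t=1$. There $A$ is symmetric and induces a form of signature $(5,1)$ on $V$, so $M$ is hyperbolic. As $\Gamma$ is then word hyperbolic, every $\Omega_t$ is strictly convex by [Be1]. ∎
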